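\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{C}\mathrm{P}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\Symp}{\operatorname{Symp}}
\newcommand{\Tors}{\operatorname{Tors}}
\newcommand{\one}{\mathbf 1}

\newtheorem{theor}{Theorem}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lem}[theor]{Lemma}

\title{Hodge numbers are not symplectic invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{primary 53D35, 32Q15; secondary 14D05, 14M10, 53C25}
\keywords{Hodge numbers, symplectic structures, fibre sums, vanishing cycles, Sasaki structures}

\begin{document}

\begin{abstract}
We construct arbitrarily large sets of symplectomorphic smooth projective fourfolds with pairwise distinct Hodge numbers. In every dimension we determine which rational linear combinations of Hodge numbers of K\"ahler manifolds are symplectic invariants. It follows that in all odd dimensions $\geq 9$ a single contact form can underlie negative Sasaki structures with different basic Hodge numbers.
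\end{abstract}

\maketitle

\section{Introduction}

A K\"ahler structure combines a complex structure with a symplectic form. Its Hodge numbers are defined by the complex structure, and do not change when this is deformed. In this paper we show that they are not determined by the symplectic form, and we find all the linear information about them that the symplectic form does retain. The basic examples are in complex dimension four, which is the smallest possible. Before stating the results we recall the topological version of the problem, the known symplectic invariants, and the related question in Sasaki geometry.

\subsection{Topological invariants}

In 1954 Hirzebruch~\cite{H} asked which linear combinations of Hodge numbers are topological invariants. Kotschick and Schreieder~\cite{KS} proved that the invariants of the oriented smooth manifold are the combinations of the Betti numbers and the signature. Hodge numbers can differ even for diffeomorphic complete intersections, as was observed in~\cite{KP,WYW} for examples of Wang and Du~\cite{WD}. These pairs have different Chern numbers, so they are not symplectomorphic.

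\subsection{Symplectic invariants}

A symplectic form determines the Chern numbers, and therefore, by the Riemann--Roch theorem, the numbers
$$\chi_p=\sum_q(-1)^qh^{p,q}\ .$$
It also determines the numbers
$$\sigma_r=\sum_{p+q=r}(-1)^qh^{p,q}\ .$$
Indeed, these vanish for odd $r$. For even $r\leq n=\dim_\C X$, the Hodge--Riemann relations show that the form $\int_Xab\,\omega^{n-r}$ on primitive cohomology of degree $r$ has signature $\sigma_r+\sigma_{r-2}$.

Together with the Betti numbers, the $\chi_p$ and the $\sigma_r$ determine all Hodge numbers when $n\leq3$. For $n=4$ they leave one parameter undetermined, which can be taken to be $h^{3,0}$. Symplectomorphic projective manifolds need not be deformation equivalent, as Catanese~\cite{Ca} showed for surfaces, but we know of no earlier example in which their Hodge numbers differ.

\subsection{Sasaki structures}

Kotschick and Placini~\cite{KP} produced manifolds of every odd dimension $\geq5$ carrying negative Sasaki structures with different basic Hodge numbers. They raised the question of how these numbers are related to the underlying contact structure; see~\cite[Remark~13]{KP}. For a regular Sasaki structure the contact \emph{form} is the prequantization of the symplectic form on the base. Thus the strongest form of non-invariance in this setting, with the contact form and the Reeb foliation fixed, leads back to the symplectic problem.

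\subsection{Statement of results}

Our main result is the following.

\begin{theor}\label{main1}
For every $k$ there is a closed simply connected $8$-manifold with an integral symplectic form $\omega$ and $k$ complex structures, such that $\omega$ is a K\"ahler form for each of them and their Hodge numbers $h^{3,0}$ are pairwise distinct. All these complex structures are projective with ample canonical bundle.
\end{theor}

The examples are abelian covers of $\CP^3\times\CP^1$. They are enough to settle the symplectic analog of Hirzebruch's problem in all dimensions.

\begin{theor}\label{main2}
A rational linear combination of Hodge numbers of compact K\"ahler manifolds of dimension $n$ is an invariant of the underlying symplectic manifold if and only if, modulo the K\"ahler symmetries, it is a linear combination of the Betti numbers, the $\chi_p$ and the $\sigma_r$. The same is true for projective manifolds with integral K\"ahler forms.
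\end{theor}

In particular, for $n\geq4$ none of the numbers $h^{p,0}$ with $3\leq p\leq n$ is a symplectic invariant. This includes the geometric genus. For Sasaki manifolds we obtain:

\begin{theor}\label{main3}
For all $n\geq4$ and all $k$ there is a contact form on a closed $(2n+1)$-manifold which underlies $k$ negative regular Sasaki structures with pairwise distinct basic Hodge numbers.
\end{theor}

Here is an outline of the proof of Theorem~\ref{main1}. We construct fourfolds $R_1,\ldots,R_k$ fibred over $\CP^1$ with the same fibre and with different $h^{3,0}$, and form their symplectic fibre sum with suitable gluing maps. The monodromy of any one summand $R_l$ can be used to reglue all the others, until the whole sum becomes an algebraic fibration with the same $h^{3,0}$ as $R_l$. For this to work, certain vanishing cycles of the other summands must be vanishing cycles of $R_l$. We first arrange this up to homotopy. We then show that homotopy is enough, once the fibre is replaced by a branched cover of high degree. The reason is that a Lagrangian sphere in a hypersurface is a subcritical isotropic sphere in the ambient manifold, where Gromov's $h$-principle applies.

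Several ingredients come from earlier work. Regluing fibre sums by monodromy is familiar from four-dimensional Lefschetz fibrations, in particular from Auroux's stable classification~\cite{A}. Sections concentrated along isotropic submanifolds were used in~\cite{BPU,AGM}, and were applied to Lagrangian spheres and Lefschetz pencils in~\cite{AMP}. The monodromy calculations rest on the work of Janssen~\cite{J} and Beauville~\cite{B}; for the action on $\pi_3$ of a hypersurface compare Randal-Williams~\cite{RW}. The use of power sums of multidegrees goes back to Libgober and Wood~\cite{LW}, and the passage from Theorem~\ref{main1} to Theorem~\ref{main2} is the method of~\cite{KS}.

\section{Fibrations and fibre sums}\label{s:sums}

Fix a closed simply connected symplectic manifold $(D,\omega)$. By a \emph{fibration} we mean a closed manifold $X$ with the following data:
\begin{itemize}
\item an almost complex structure $\mathcal J$, and a $\mathcal J$-holomorphic map $\pi\colon X\to\CP^1$ with finitely many critical values,
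\item a closed two-form $\Omega$ with $\Omega(v,\mathcal Jv)>0$ for all non-zero $v\in\ker d\pi$,
\item a \emph{marking}, that is, a symplectomorphism $\iota$ from $(D,\omega)$ onto a regular fibre.
\end{itemize}
We write $X\sim X'$ if, up to diffeomorphism, two fibrations are joined by a smooth path of such data. For $\varphi\in\pi_0\Symp(D)$ we denote by $X^\varphi$ the same fibration with the marking $\iota\circ\varphi$.

Near the marked fibre the data can be deformed to those of a product, changing $\Omega$ by an exact form that vanishes on the fibres. The fibre sum $X\#X'$ is obtained by removing product neighbourhoods of the marked fibres and inserting $D\times(\text{annulus})$; compare~\cite{G}. We mark a fibre of the inserted piece. This operation is commutative and associative on equivalence classes, and $(X\#X')^\varphi=X^\varphi\#X'^\varphi$. Set
$$\Gamma(X)=\{\varphi\in\pi_0\Symp(D)\mid X\#Z^\varphi\sim X\#Z\text{ for all fibrations }Z\}\ .$$

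\begin{lem}\label{l:Gamma}
The set $\Gamma(X)$ is a group which depends only on the equivalence class of $X$, and contains the monodromy group of $X$. Moreover, $\Gamma(X)\subset\Gamma(X\#X')$ and $\Gamma(X^\varphi)=\varphi^{-1}\Gamma(X)\varphi$.
\end{lem}
\begin{proof}
We may think of $Z$ as attached to $X$ along a regular fibre next to the marked one. Move this fibre around a loop of regular values that avoids the marked fibre. The sum varies in a smooth family, and the gluing map returns composed with the monodromy of the loop. The other assertions are immediate from the definition.
\end{proof}

Let $\theta$ be a K\"ahler form of area one on $\CP^1$.

\begin{lem}\label{l:Moser}
Suppose that $X\sim X'$, and that the kernel of $H^2(X;\mathbb R)\to H^2(D;\mathbb R)$ is spanned by $[\pi^*\theta]$. Then there is a constant $a'$ such that $\Omega+a\pi^*\theta$ and $\Omega'+(a-a')\pi'^*\theta$ are symplectomorphic for all large $a$.
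\end{lem}
\begin{proof}
Along a path of fibrations we have $[\Omega_s]=[\Omega_0]+a_s[\pi_s^*\theta]$. The forms $\Omega_s+(a-a_s)\pi_s^*\theta$ are cohomologous, and by compactness they tame $\mathcal J_s$ for large $a$. Now apply Moser's theorem.
\end{proof}

\section{Families of complete intersections}\label{s:families}

\subsection{Parameter spaces}

Let $J$ be a finite set, with an integer $m_j\geq5$ for each $j\in J$. Let $P_J$ be the projective space with homogeneous coordinates $x_0,\ldots,x_3$ and $w_j$, $j\in J$. Let $\cA_J$ be the space of systems $F=(F_j)_{j\in J}$ of forms of degrees $m_j$. For a family $\cS$ of systems, $\cS^\circ$ denotes the set of those that cut out a smooth threefold transversally.

We fix general forms $g_j(x)$ of degree $m_j$, and take as base point the system
$$F_j=w_j^{m_j}-g_j(x)\ .$$
Its zero set $Y_J$ is an abelian cover of $\CP^3$, which we equip with the Fubini--Study form of $P_J$. Symplectic parallel transport defines the monodromy $\rho\colon\pi_1(\cA_J^\circ)\to\pi_0\Symp(Y_J)$.

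For $I\subsetneq J$ the projection $Y_J\to Y_I$ is a composition of cyclic covers. We use the Lefschetz theorem in the following form~\cite{Co}: a cyclic cover of a projective $n$-fold branched along a smooth ample divisor is an $n$-connected map.

The base equations with indices in $I$ define a cone over $Y_I$ in $P_J$, whose vertex $V$ is given by $x=0$ and $w_i=0$ for $i\in I$. Let $\cP_{I,J}$ consist of the systems which contain these equations, and whose remaining equations have no common zero on $V$. We call the restriction of the remaining equations to $V$ the \emph{leading part}. Let $\cQ_{I,J}\subset\cP_{I,J}$ be the affine space of systems with leading part $(w_j^{m_j})_{j\notin I}$. The zero sets of all these systems project to $Y_I$.

Away from $V$, the forms of degree $m_j$ vanishing on $V$ have arbitrary jets of order $<m_j$ at one point, and arbitrary $1$-jets at two points. The usual incidence argument therefore shows that the singular members form an irreducible hypersurface in each of $\cP_{I,J}$ and $\cQ_{I,J}$, and that a general singular member has just one node. We call this hypersurface the discriminant.

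A \emph{vanishing path} is a path of smooth members starting at the base point, except that it ends at a system $F^*$ with just one node. We require its last segment to be a line $F^*+tF'$ transverse to the discriminant, along which only one equation varies. A vanishing path determines a meridian of the discriminant and a Lagrangian sphere in $Y_J$. The monodromy of the meridian is the Dehn twist about this sphere; see~\cite[Section~16]{Sei}. In each of $\cP_{I,J}^\circ$ and $\cQ_{I,J}^\circ$ all meridians are conjugate.

\subsection{Algebraic fibrations}

We apply Section~\ref{s:sums} with $D=Y_J$. For $c\in\Z_{\geq0}^J$ consider the $P_J$-bundle over $\CP^1$ in which $x_i$ has bidegree $(1,0)$ and $w_j$ has bidegree $(1,c_j)$. Let $t$ be an affine coordinate on $\CP^1$, and define $X(c)$ by the equations
$$w_j^{m_j}=g_j(x,t)\ ,$$
where $g_j(x,t)$ is general of bidegree $(m_j,m_jc_j)$ subject to $g_j(x,0)=g_j(x)$. This is a smooth abelian cover of $\CP^3\times\CP^1$. It is a fibration, marked at $t=0$, with $\Omega$ the curvature form of the relative $\mathcal O(1)$ for a Hermitian metric that is standard at $t=0$. For large $a$ the form $\Omega+a\pi^*\theta$ is K\"ahler.

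We write $\one_N$ for the indicator function of $N\subset J$, and $\one_j$ if $N=\{j\}$.

\begin{lem}\label{l:sum}
We have $X(c+c')\sim X(c)\#X(c')$. If $c\neq0$ and $I=\{j\mid c_j=0\}$, then the projection $X(c)\to Y_I\times\CP^1$ is $4$-connected.
\end{lem}
\begin{proof}
Over the rational curve $tt'=\varepsilon$ consider the equations
$$w_j^{m_j}=g_j(x,t)+g_j'(x,t')-g_j(x)\ .$$
They define a fibration of type $c+c'$. For small $\varepsilon$ all fibres over the neck of the curve are close to $Y_J$, and over the two remaining discs the fibration is close to $X(c)$ and to $X(c')$. Deforming the equations to constant ones on the neck gives the fibre sum. The second statement is the Lefschetz theorem, since divisors of bidegree $(m_j,m_jc_j)$ with $c_j>0$ are ample.
\end{proof}

Suppose $X$ belongs to a family of algebraic fibrations parametrised by a Zariski open subset of an affine bundle over some $\cS^\circ$, the bundle projection being given by the marked fibre. Then we say that $X$ \emph{deforms over} $\cS^\circ$. After a small perturbation every loop in $\cS^\circ$ lifts to a loop of fibrations based at $X$. Hence $X^\varphi\sim X$ for all $\varphi\in\rho(\pi_1(\cS^\circ))$, and by Lemma~\ref{l:Gamma} these $\varphi$ normalise $\Gamma(X)$.

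Set $R_I=X(\one_{J\setminus I})$.

\begin{lem}\label{l:R}
The group $\Gamma(R_I)$ contains the Dehn twist of every vanishing path in $\cP_{I,J}$. Moreover, $R_I$ is a deformation of a Lefschetz fibration whose fibres are members of $\cQ_{I,J}$.
\end{lem}
\begin{proof}
Keep the equations with indices in $I$, and allow the others to be arbitrary of bidegree $(m_j,m_j)$. The coefficient of a monomial of degree $a$ in the variables $w_j$, $j\notin I$, is then a polynomial of degree $\leq m_j-a$ in $t$. Thus the leading part is constant, and we require it to have no zero on $V$. This shows that $R_I$ deforms over $\cP_{I,J}^\circ$.

All coefficients outside the leading part have arbitrary $1$-jets at every point of $\CP^1$. So a general member with leading part $(w_j^{m_j})$ meets the discriminant only transversally at general points, and is a Lefschetz fibration. We can choose it to have a singular fibre, by prescribing a transverse intersection at $t=1$ and perturbing. Hence $\Gamma(R_I)$ contains the monodromy of one meridian. It is normalised by $\rho(\pi_1(\cP_{I,J}^\circ))$, so it contains the monodromy of all of them.
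\end{proof}

The next lemma allows us to exchange two equations of the same degree.

\begin{lem}\label{l:swap}
Let $j\neq j'$ be indices with the same odd degree $m$. There is a loop $\lambda$ in $\cA_J^\circ$, changing only $F_j$ and $F_{j'}$, such that $X(\one_j)^{\rho(\lambda)}\sim X(\one_{j'})$. For every $I$ not containing $j$ or $j'$, this loop lies in $\cP_{I,J}^\circ$ and is a product of meridians of vanishing paths in $\cP_{I,J}$ and their inverses.
\end{lem}
\begin{proof}
Rotate the pair of variables $(w_j,w_{j'})$ to $(w_{j'},-w_j)$, and at the same time rotate the pair of equations $(F_j,F_{j'})$ to $(-F_{j'},F_j)$. Since $m$ is odd, we arrive at the base system with $(g_j,g_{j'})$ replaced by $(-g_{j'},g_j)$. Return to the base point by varying these two forms, avoiding singular members. This defines $\lambda$, up to the choice of orientation.

The rotation is unitary, and it carries $X(\one_j)$ to a fibration of type $\one_{j'}$. The return path lifts to a deformation of this fibration to $X(\one_{j'})$. This proves the first claim.

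Along $\lambda$ the leading parts of $F_j$ and $F_{j'}$ describe a loop in the space of pairs of binary forms of degree $m$ without common zeros. Evaluation at a point fibres this space over $\C^2\setminus\{0\}$, with fibre the space of coprime pairs of monic polynomials. The latter has fundamental group $\Z$ by~\cite[Proposition~6.4]{Se}. It follows that loops of pairs of forms are classified by the winding number of the resultant. The rotations have determinant one, so the resultant is constant along our loop.

As $\cP_{I,J}$ is an affine bundle over the space of leading parts, $\lambda$ is null-homotopic in $\cP_{I,J}$. A null-homotopy transverse to the discriminant gives the second claim.
\end{proof}

\section{Homotopy classes of vanishing cycles}\label{s:lattices}

\subsection{A choice of multidegrees}

\begin{lem}\label{l:degrees}
There are arbitrarily large sets of complete intersection threefolds, defined by equations of odd degrees $\geq5$, with the same total degree and the same Euler characteristic, but with pairwise distinct $h^{3,0}$.
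\end{lem}
\begin{proof}
For a multidegree $(d_i)$ put $d=\prod d_i$ and $p_r=4-\sum_i(d_i^r-1)$. The power sums of the Chern roots are $p_r$ times the powers of the hyperplane class, so
$$c_3=\frac d6\,(p_1^3-3p_1p_2+2p_3)\ ,\qquad 1-h^{3,0}=\frac d{48}\,p_1(p_1^2-p_2)\ .$$

The functions $1$, $a$, $3^a$, $9^a$, $27^a$ of an integer $a\geq2$ are linearly independent. Hence there are an integer $N>0$ and, for $r=2,3$, two lists $A_r$, $B_r$ of numbers of the form $3^a$, $a\geq2$, with the following properties. They have the same length and the same product, and replacing $A_r$ by $B_r$ increases $p_r$ by $N$ without changing the other two of $p_1,p_2,p_3$.

Let $\ell$ be odd. Consider the move that replaces two copies of $A_2$ by $B_2$, and six copies of $\ell B_3$ by $\ell A_3$. It preserves $d$ and $p_1$, adds $2N$ to $p_2$, and adds $-6N\ell^3$ to $p_3$. If $p_1=-2\ell^3$, it therefore preserves $c_3$ and changes $h^{3,0}$ by a fixed non-zero amount.

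Start with enough copies of $A_2$ and $\ell B_3$ to apply this move as often as required. For this list $p_1$ is even and $O(\ell)$. So for large $\ell$ we can achieve $p_1=-2\ell^3$ by adding one more odd degree.
\end{proof}

Fix $k$, and choose $2k$ such multidegrees, of total degree $d$. We index them by disjoint sets $I_1,\ldots,I_{2k}$, and put
$$S=I_1\sqcup\cdots\sqcup I_{2k}\sqcup\{0\}\ ,\qquad T=S\sqcup\bar S\ .$$
Here $m_0\geq25$ is odd and so large that $b_3(Y_S)\geq6\,b_3(Y_{I_i})$. The set $\bar S$ is a second copy of $S$, with $m_{\bar\jmath}=m_j$.

\subsection{Vanishing classes}

Let $Y$ be a complete intersection threefold of degree $\delta$. The circle bundle $M\to Y$ of the hyperplane class is $2$-connected, so $\pi_3(Y)=H_3(M)$. Whitehead's exact sequence gives
$$0\longrightarrow\Z/\delta\longrightarrow\pi_3(Y)\longrightarrow H_3(Y)\longrightarrow0\ ,$$
where $\Z/\delta$ is generated by the composition of the Hopf map with a generator of $\pi_2(Y)$. We pull back the intersection form $\langle\ ,\ \rangle$ to $\pi_3(Y)$. The Dehn twist about a sphere in the class $v$ acts by the transvection $\tau_v(x)=x\pm\langle x,v\rangle v$, with a fixed sign.

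The equations of $Y$ identify its stable normal bundle with a bundle pulled back from $\CP^\infty$. Wall's self-intersection number of framed immersions~\cite[Theorems~1.1 and~5.2]{W} therefore defines a function
$$\mu\colon\pi_3(Y)=\pi_4(\CP^\infty,Y)\longrightarrow\Z/2\ ,\qquad\mu(x+y)=\mu(x)+\mu(y)+\langle x,y\rangle\ .$$
This construction works in families, so $\mu$ is preserved by monodromy. For odd $\delta$ it descends to $H_3(Y)$.

We use the following result on skew-symmetric vanishing lattices.

\begin{theor}[Janssen~\cite{J}, see also~\cite{B}]\label{t:Janssen}
Let $W$ be a free abelian group of finite rank with an alternating form and a quadratic refinement $\mu$. Let $\Delta$ be a generating set on which $\mu=1$, and which is a single orbit of the group generated by the $\tau_v$, $v\in\Delta$. Assume that $\Delta$ contains six elements with intersection diagram $E_6$. Then
$$\Delta=\{v\in W\mid\mu(v)=1,\ \langle v,W\rangle=\Z\}\ .$$
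If $W$ is unimodular, the $\tau_v$ generate the group of all isometries preserving $\mu$.
\end{theor}

We also use an elementary fact. Every vector of a unimodular alternating lattice lies in a hyperbolic plane. So, in such a lattice of rank $2n$, the common kernel of $r$ linear forms contains a unimodular sublattice of rank $2n-2r$.

Let $J$ be $S$ or $T$, let $I$ be empty or one of the $I_i$, and set
$$K_{I,J}=\ker\big(\pi_3(Y_J)\to\pi_3(Y_I)\big)\ ,\qquad\Delta_{I,J}=\{v\in K_{I,J}\mid\mu(v)=1,\ \langle v,K_{I,J}\rangle=\Z\}\ .$$

\begin{lem}\label{l:Delta}
The classes of the oriented spheres of vanishing paths in $\cQ_{I,J}$ are exactly the elements of $\Delta_{I,J}$. The same holds for $\cP_{I,J}$.
\end{lem}
\begin{proof}
Write $K=K_{I,J}$, and let $\Delta$ be the set of classes obtained from $\cQ_{I,J}$. The projection to $Y_I$ is defined on all members of $\cP_{I,J}$. Hence $\Delta\subset K$, and $\pi_1(\cP_{I,J}^\circ)$ preserves $K$. Since all meridians are conjugate, the statement for $\cP_{I,J}$ will follow from that for $\cQ_{I,J}$.

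First we show that $\Delta$ generates $K$. Let $R$ be the Lefschetz fibration of Lemma~\ref{l:R}, and let $M_R$ be the circle bundle of the relative hyperplane class over it. By Lemma~\ref{l:sum} the projection gives $H_3(M_R)\cong\pi_3(Y_I)$. Removing the part $M$ over a regular fibre does not change $H_3(M_R)$, because $H_1(M)=H_2(M)=0$. The complement of a regular fibre in $R$ is obtained from $Y_J$ by attaching $4$-cells along vanishing spheres. So $H_3(M_R)$ is the quotient of $\pi_3(Y_J)$ by the classes of these spheres, as required.

Since $m_0\geq25$, some member of $\cQ_{I,J}$ has a singularity $z_1^3+z_2^{23}+z_3^2+z_4^2$. Its vanishing cycles span a unimodular sublattice of $K$ of rank $44$, and include an $E_6$ configuration. The group $\pi_1(\cQ_{I,J}^\circ)$ is generated by meridians, which are all conjugate. Also $(\tau_v\tau_{v'})^3v=-v$ if $\langle v,v'\rangle=1$. Therefore $\Delta$ is a single orbit of the group generated by its transvections. As these preserve $\mu$, we have $\mu=1$ on $\Delta$. Thus $\Delta\subset\Delta_{I,J}$, and, the torsion being of odd order, Theorem~\ref{t:Janssen} applies to $K/\Tors$.

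To deal with the torsion, join two elements of $\Delta$ by an edge if their intersection number is $\pm1$. We claim that this graph is connected. This can be checked in $K/\Tors$, where the image of $\Delta$ is now known.

Given $v_1,v_2\in\Delta$, choose $u_i\in K$ with $\langle v_i,u_i\rangle=1$. There is a unimodular sublattice of rank $36$ orthogonal to these four vectors. In it choose $a,b,c$ with $\mu=1$, with $\langle a,b\rangle=1$, and with $c$ orthogonal to $a$ and $b$. One of $u_i+a$ and $u_i+a+c$ has $\mu=1$, and this vector is joined to both $v_i$ and $b$. This proves the claim.

So we can choose a finite connected subset of $\Delta$ which generates $K$ and contains an $E_6$ configuration. Let $W$ be the free abelian group on this subset, with the form and $\mu$ pulled back from $K$. By connectedness its basis lies in a single orbit of the group generated by the basic transvections. This orbit maps into $\Delta$. By Theorem~\ref{t:Janssen} it contains every lift of every element of $\Delta_{I,J}$.
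\end{proof}

\begin{prop}\label{p:match}
After renumbering the $I_i$, there are loops $\gamma_1,\ldots,\gamma_k$ in $\cA_S^\circ$ such that the monodromy of $\gamma_i$ maps $K_{I_1,S}$ onto $K_{I_i,S}$.
\end{prop}
\begin{proof}
Let $H=H_3(Y_S)$, and let $\Z/\delta$ be the torsion subgroup of $\pi_3(Y_S)$. Apply Lemma~\ref{l:Delta} with $I=\emptyset$, so that $K_{I,S}=\pi_3(Y_S)$. By Theorem~\ref{t:Janssen} the monodromy group induces all isometries of $H$ preserving $\mu$. It also contains the maps $\tau_v^{-1}\tau_{v+\eta}\colon x\mapsto x\pm\langle x,v\rangle\eta$ for $v\in\Delta_{\emptyset,S}$ and $\eta\in\Z/\delta$. These generate the group $\mathrm{id}+\operatorname{Hom}(H,\Z/\delta)$.

The projection $Y_S\to Y_{I_i}$ is surjective on $H_3$, and induces the surjection $\Z/\delta\to\Z/d$ on the torsion of $\pi_3$. Hence the torsion subgroup of $K_{I_i,S}$ does not depend on $i$. The image of $K_{I_i,S}$ in $H$ is $\Lambda_i^\perp$, where $\Lambda_i$ is the image of the transfer $H_3(Y_{I_i})\to H$.

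The sublattices $\Lambda_i$ are primitive and have the same rank $r$. Their forms are $\delta/d$ times unimodular ones, and $\delta/d$ is odd. So $\mu|_{\Lambda_i}$ has an Arf invariant, and we may assume that this is the same for $i=1,\ldots,k$. Since $Sp(r,\Z)\to Sp(r,\Z/2)$ is onto, there is then an isometry $\Lambda_1\to\Lambda_i$ preserving $\mu$.

This isometry extends to $H$. To see this, choose a basis $a_1,\ldots,a_r$ of $\Lambda_1$ and vectors $b_1,\ldots,b_r\in H$ with $\langle a_s,b_{s'}\rangle=\delta_{ss'}$. As $H$ has rank $\geq6r$, there is a unimodular sublattice of rank $2r$ orthogonal to all these vectors. Adding suitable elements of it to the $b_s$, we make them pairwise orthogonal. Now the $a_s$ and $b_s$ span a unimodular sublattice, whose Gram matrix depends only on that of the $a_s$. Do the same with the corresponding basis of $\Lambda_i$, and choose any isometry between the orthogonal complements.

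For this extension $\psi$ we have $\mu\circ\psi=\mu+\langle\,\cdot\,,v\rangle$ for some $v$. Since $\mu\circ\psi=\mu$ on $\Lambda_1$, we can take $v\in\Lambda_1^\perp$. Comparing Arf invariants gives $\mu(v)=0$. Then $\psi\circ\tau_v$ preserves $\mu$ and still maps $\Lambda_1$ to $\Lambda_i$, so it is induced by monodromy.

After applying this monodromy element, $K_{I_1,S}$ and $K_{I_i,S}$ have the same torsion and the same image in $H$. They differ by a homomorphism $\Lambda_i^\perp\to\Z/d$. As $\Lambda_i^\perp$ is a direct summand, this is induced by a homomorphism $H\to\Z/\delta$, and a further monodromy element removes the difference.
\end{proof}

\section{Lagrangian spheres in covers of high degree}\label{s:flex}

We now add one more index, setting $U=T\sqcup\{*\}$ with $m_*=e$, and write $w$ for $w_*$. From here on the fibre is $D=Y_U$, and $R_I=X(\one_{U\setminus I})$.

Let $\cB\subset\cA_U$ consist of the systems $(F,G)$ with $F\in\cA_T^\circ$, and with $G$ a form of degree $e$ that is monic in $w$. Their zero sets are $e$-sheeted branched covers of the zero sets of the $F$.

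Let $\alpha$ be a vanishing path in $\cA_T$. A \emph{lift} of $\alpha$ is a path of systems $(F,G)$ starting at the base point, in which $F$ runs along $\alpha$, possibly with pauses. We require that it stays in $\cB^\circ$ until its endpoint, that $G$ is constant near the end, and that the final zero set has exactly $e$ singular points. These are nodes lying over the node of $\alpha$. A lift determines $e$ disjoint Lagrangian spheres in $D$. It also determines a lift of the meridian of $\alpha$, whose monodromy is the product of the Dehn twists about these spheres.

The following is the only step that uses symplectic flexibility.

\begin{prop}\label{p:flex}
Let $\alpha$ and $\alpha'$ be vanishing paths in $\cA_T$ whose spheres, suitably oriented, represent the same element of $\pi_3(Y_T)$. For all sufficiently large $e$ there are lifts of $\alpha$ and $\alpha'$ such that one of the spheres of the first lift is Lagrangian isotopic in $D$ to one of the spheres of the second.
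\end{prop}
\begin{proof}
Let $Q\subset P_U$ be the cone over $Y_T$ with its vertex removed. This is a K\"ahler fourfold, which contains $Y_T=Q\cap\{w=0\}$ as a deformation retract. The spheres $L$ and $L'$ of $\alpha$ and $\alpha'$ are isotropic in $Q$. We write $P_U=\mathbb P(\C^N)$, and denote the Hermitian product on $\C^N$ by $(\ ,\ )$. Note that $Q$, $L$ and $L'$ do not depend on $e$.

\medskip\noindent
\emph{Step 1: $L$ and $L'$ are isotopic through isotropic spheres in $Q$.}
Fix a framing of $S^3$. To a map $S^3\to Q$ covered by a complex monomorphism $TS^3\otimes\C\to TQ$ we associate a map $S^3\to GL(N,\C)$ with the following columns:
\begin{itemize}
\item a lift $\zeta$ of the map to the unit sphere of $\C^N$,
\item the horizontal lifts of the images of the three framing vectors,
\item a unit vector $\nu$ which is tangent to the affine cone over $Q$ and Hermitian orthogonal to the previous columns,
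\item the gradients of the $F_j$, $j\in T$.
\end{itemize}
The choices of $\zeta$ and $\nu$ are unique up to homotopy, so we get an invariant $\kappa\in\pi_3(GL(N,\C))=\Z$. The maps from $\pi_3(U(4))$ to $\pi_3(U(4)/U(1))$ and to $\pi_3(U(N))$ are isomorphisms. Hence a homotopy between two such maps is covered by a homotopy of monomorphisms if and only if their invariants $\kappa$ agree.

For a vanishing sphere, $\kappa$ is constant under transport along the vanishing path, with $Q$ varying accordingly. Near the node the sphere is modelled on the real points of $z_1^2+\cdots+z_4^2=t$, and all but one of the equations cut out a smooth fourfold with coordinates $z_i$. So, with the parametrisation given by this model, $\kappa$ is the stabilisation of the class of
$$S^3\longrightarrow GL(4,\C)\ ,\qquad p\longmapsto(\text{framing of }T_pS^3,\ p)\ .$$
This does not depend on the node or on the coordinates, and both orientations of the sphere arise from such coordinates. Thus $\kappa(L)=\kappa(L')$.

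The spheres $L$ and $L'$ are homotopic by assumption. By Gromov's parametric $h$-principle for subcritical isotropic immersions, see~\cite[Sections~12.4 and~14.1]{EM}, they are regularly homotopic through isotropic immersions. Since $2\cdot3+1<8$, a generic such homotopy is an isotopy $L_s$, $s\in[0,1]$.

\medskip\noindent
\emph{Step 2: Hypersurfaces following the isotopy.}
Being isotropic and simply connected, $L_s$ lifts to a horizontal submanifold $\hat L_s$ of the unit sphere, smoothly in $s$. Choose $\nu$ along $\hat L_s$ as in Step~1, equal to the unit vector in the $w$-direction for $s=0$ and $s=1$. Define forms of degree $e$ by
$$G_s(z)=\int_{\hat L_s}(z,\nu(\zeta))\,(z,\zeta)^{e-1}\,d\zeta\ .$$
For $z_0,\zeta\in\hat L_s$ at distance $r$ we have
$$(z_0,\zeta)=1-\tfrac12r^2+O(r^3)\ ,\qquad|(z_0,\zeta)|\leq1-c\,r^2\ ,\qquad(z_0,\nu(\zeta))=O(r^2)\ ,$$
with $c>0$. Let $u$ be orthogonal to $z_0$, and let $\xi_1,\xi_2,\xi_3$ be an orthonormal basis of $T_{z_0}\hat L_s$. Rescaling the integration variable by $\sqrt e$ and using dominated convergence, we find as $e\to\infty$ that
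\begin{align*}
e^2\,G_s\big(z_0+u/\sqrt e\,\big)\ \longrightarrow\ &(u,\nu(z_0))\int_{T_{z_0}\hat L_s}\exp\big((u,\xi)-\tfrac12|\xi|^2\big)\,d\xi\\
=\ &(2\pi)^{3/2}\,(u,\nu(z_0))\,\exp\Big(\tfrac12\sum_i(u,\xi_i)^2\Big)\ .
\end{align*}
The convergence is uniform in $s$ and $z_0$, and locally uniform in $u$. As the functions are holomorphic in $u$, all derivatives converge too.

Now multiply the Fubini--Study metric by $e$. In this metric, on any ball of fixed radius around a point of $L_s$, the hypersurface $D_s=Q\cap\{G_s=0\}$ is smooth for large $e$ and converges in $C^\infty$ to the complex span of the tangent space of $L_s$. So the nearest point projection takes $L_s$ to a sphere $\tilde L_s\subset D_s$ whose $C^\infty$-distance from $L_s$ tends to zero.

Since $L_s$ is isotropic, the homotopy formula gives $e\,\omega|_{\tilde L_s}=d\beta_s$ with $\beta_s\to0$ in $C^1$. Extend $\beta_s$ to the tubular neighbourhood of radius one of $\tilde L_s$ in $D_s$, and cut it off there. For large $e$ the forms $e\,\omega-a\,d\beta_s$, $a\in[0,1]$, are symplectic on this neighbourhood. Moser's argument then moves $\tilde L_s$ to a Lagrangian sphere in the smooth part of $D_s$, depending smoothly on $s$.

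For $s=0$ we have $G_0=wB$, where
$$B(z)=\int_{\hat L}(z,\zeta)^{e-1}\,d\zeta\ .$$
The same calculation gives $e^{3/2}B\to(2\pi)^{3/2}$ on $\hat L$. So $D_0$ coincides with $Y_T$ near $L$, and the Lagrangian sphere just constructed is $L$ itself. Likewise we get $L'$ for $s=1$.

\medskip\noindent
\emph{Step 3: Continuation to the nodes.}
Transport $L$ along $\alpha$, inside $\{w=0\}$, and let $B$ vary with it by the same formula. We stop at the sphere $L^\varepsilon$ with parameter $t=\varepsilon$ on the last segment of $\alpha$. Here $\varepsilon$ is small and independent of $e$. For large $e$ the form $B$ has no zeros on any of these spheres.

The spheres $L^t$ with $t\leq2\varepsilon$, together with the node, form the Lefschetz thimble $\Theta$. This is an embedded isotropic $4$-disc in $P_U$. Let $\hat\Theta$ be its horizontal lift extending $\hat L^\varepsilon$. Let $f$ be a cut-off function supported in its interior, and equal to one near the part $t\leq\varepsilon$. The form
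$$B'(z)=\int_{\hat\Theta}f(\zeta)\,(z,\zeta)^{e-1}\,d\zeta$$
satisfies $e^2B'\to(2\pi)^2$ on that part. Both $B$ and $B'$ have positive real part on $\hat L^\varepsilon$. So we can pause at $t=\varepsilon$ and interpolate linearly from $B$ to $B'$, without creating zeros on $L^\varepsilon$. We then follow $\alpha$ to its end with $G=wB'$. Do the same for $\alpha'$.

Now fix a large $e$. We have a path of systems $(F,G)$ in which $F$ runs backwards along $\alpha$, rests at the base point, and then runs along $\alpha'$. The zero sets contain a continuous family of Lagrangian spheres in their smooth loci. At each end these spheres sweep out the thimble of a node.

Perturb the forms $G$ by an arbitrarily small amount, keeping them constant on the two final segments. For a general perturbation the coefficient of $w^e$ never vanishes, the zero sets are smooth except at the ends, and at each end there are exactly $e$ nodes. Indeed, each of these conditions fails only in real codimension two. Near the two thimbles the zero sets change to graphs over the old ones, so the nodes and their vanishing cycles persist. The compact family of Lagrangian spheres in between persists by Moser's argument.

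Finally, divide $G$ by the coefficient of $w^e$. Connect a point of the middle part of the path to the base point of $\cB^\circ$, varying only $G$. The two halves of the path are then the required lifts.
\end{proof}

\begin{prop}\label{p:absorb}
Let $I$ be one of the $I_i$, and let $\alpha'$ be a vanishing path in $\cA_T$ whose sphere represents an element of $\Delta_{I,T}$. If $e$ is sufficiently large, then every loop in $\cB^\circ$ whose projection to $\cA_T^\circ$ is homotopic to the meridian of $\alpha'$ has monodromy in $\Gamma(R_I)$.
\end{prop}
\begin{proof}
Let $\Gamma_0$ be the image under $\rho$ of the kernel of $\pi_1(\cB^\circ)\to\pi_1(\cA_T^\circ)$. We first show that $\Gamma_0\subset\Gamma(R_I)$.

The space $\cB$ is the product of $\cA_T^\circ$ with an affine space, and its discriminant is irreducible. So the kernel is normally generated by one meridian, which we can take in the fibre $\cQ_{T,U}$. By Lemma~\ref{l:R} its monodromy lies in $\Gamma(R_T)$. The fibration $R_T=X(\one_*)$ deforms over $\cB^\circ$, by allowing any $F\in\cA_T^\circ$ and any monic last equation of bidegree $(e,e)$. Hence $\Gamma_0\subset\Gamma(R_T)$. Since $R_T$ is a summand of $R_I$, the claim follows. It is therefore enough to treat a single lift of the meridian.

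By Lemma~\ref{l:Delta} there is a vanishing path $\alpha$ in $\cQ_{I,T}$ whose sphere has the same class as that of $\alpha'$. Take the lifts $\hat\alpha$ and $\hat\alpha'$ given by Proposition~\ref{p:flex}.

The path $\hat\alpha$ lies in $\cP_{I,U}$. Its final zero set has nodes $(y,w_1),\ldots,(y,w_e)$, where $y$ is the node of $\alpha$ and the $w_a$ here denote the distinct roots of $G$ over $y$. Let $\sum_{j\in T}\ell_j\,dF_j(y)=0$ be the linear relation at the node. As the cone over $Y_I$ is smooth at $y$, some $\ell_j$ with $j\notin I$ is non-zero. Near the endpoint the discriminant of $\cP_{I,U}$ has $e$ smooth branches, with tangent hyperplanes
$$\sum_{j\in T\setminus I}\ell_j\,\dot F_j(y,w_a)=0\ ,\qquad a=1,\ldots,e\ .$$
These hyperplanes are distinct, because in $\cP_{I,U}$ the variations $\dot F_j$ may involve $w$. So we can modify the end of $\hat\alpha$ to reach a general point of any one branch. Each of the $e$ spheres of $\hat\alpha$ is thus the sphere of a vanishing path in $\cP_{I,U}$. By Lemma~\ref{l:R} its Dehn twist lies in $\Gamma(R_I)$. Hence so does the twist about one of the spheres of $\hat\alpha'$.

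Finally, the $e$ spheres of $\hat\alpha'$ lie in one orbit of $\Gamma_0$. Indeed, the pairs consisting of a form $G$ and one of its roots over the node of $\alpha'$ form an irreducible variety. So loops of general forms $G$ permute the $e$ nodes transitively. Performing such a loop over a fixed $F$ close to the end of $\alpha'$ gives an element of $\Gamma_0$ which permutes the spheres in the same way. Thus all $e$ twists lie in $\Gamma(R_I)$, and so does their product, which is the monodromy of the lifted meridian.
\end{proof}

\section{Symplectomorphic fourfolds}

We can now assemble the examples.

\begin{proof}[Proof of Theorem~\ref{main1}]
Consider the systems in which the equations with indices in $S$ form an element of $\cA_S^\circ$, and all other equations have the form $w_j^{m_j}-g_j$, with $g_j$ a form on $P_S$. Denote these families by $\cS_T\subset\cA_T$ and $\cS_U\subset\cA_U$.

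Lift the loops $\gamma_i$ of Proposition~\ref{p:match} to loops in $\cS_T^\circ$. The monodromy of the lifts commutes up to homotopy with the projection $Y_T\to Y_S$, and it preserves $\mu$ and the intersection form. Therefore it maps $\Delta_{I_1,T}$ onto $\Delta_{I_i,T}$. For $j\in S$ let $\lambda_j$ be the loop in $\cA_T^\circ$ given by Lemma~\ref{l:swap} for the pair $j,\bar\jmath$.

Let $i,l\leq k$ and $j\in S\setminus I_i$. By Lemmas~\ref{l:swap} and~\ref{l:Delta}, the loop $\lambda_j$ is a product of meridians, and their inverses, of vanishing paths with classes in $\Delta_{I_i,T}$. Conjugating by the lift of $\gamma_i\gamma_l^{-1}$ turns these into vanishing paths with classes in $\Delta_{I_l,T}$. Altogether only finitely many vanishing paths arise in this way, and none of them depends on $e$. We fix $e$ so large that Proposition~\ref{p:absorb} applies to all of them.

Lift the $\gamma_i$ further to $\cS_U^\circ\subset\cB^\circ$, and let $\varphi_i\in\pi_0\Symp(D)$ be their monodromies. After a small perturbation, the loops $\lambda_j$ lift to the loops of Lemma~\ref{l:swap} for $J=U$, and these lie in $\cB^\circ$. Let $s_j$ be their monodromies. Writing $\varphi=\varphi_i\varphi_l^{-1}$, we have the following three facts:
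\begin{align}
X(\one_j)^{s_j}&\sim X(\one_{\bar\jmath})&&\text{for }j\in S\ ,\label{e1}\\
\varphi^{-1}s_j\varphi&\in\Gamma(R_{I_l})&&\text{for }j\in S\setminus I_i\ ,\label{e2}\\
X(\one_j)^\varphi&\sim X(\one_j)&&\text{for }j\in U\setminus S\ .\label{e3}
\end{align}
The first is Lemma~\ref{l:swap}, and the second is Proposition~\ref{p:absorb}. The third holds because for $j\notin S$ the fibration $X(\one_j)$ deforms over $\cS_U^\circ$, as an abelian cover of the product of a member of $\cA_S^\circ$ with $\CP^1$.

For $j\in S\setminus I_i$, applying~\eqref{e2}, \eqref{e1} and~\eqref{e3} in turn gives
$$R_{I_l}\#X(\one_j)^\varphi\ \sim\ R_{I_l}\#X(\one_j)^{s_j\varphi}\ \sim\ R_{I_l}\#X(\one_{\bar\jmath})^\varphi\ \sim\ R_{I_l}\#X(\one_{\bar\jmath})\ .$$
By Lemma~\ref{l:sum}, $R_{I_i}$ is the fibre sum of the $X(\one_j)$ with $j\in U\setminus I_i$. Treating these summands one at a time, we obtain
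$$R_{I_l}\#R_{I_i}^\varphi\ \sim\ R_{I_l}\#X(c^i)\ ,\qquad\text{where }\ c^i=\one_{U\setminus S}+\sum_{j\in S\setminus I_i}\one_{\bar\jmath}\ .$$

Now form the fibre sum
$$Z=R_{I_1}^{\varphi_1}\#\cdots\#R_{I_k}^{\varphi_k}\ .$$
For every $l$ we have shown that
$$Z^{\varphi_l^{-1}}\ \sim\ X_l:=X\Big(\one_{U\setminus I_l}+\sum_{i\neq l}c^i\Big)\ .$$
The fibrations $Z^{\varphi_l^{-1}}$ differ only in their markings.

The $c^i$ vanish on $S$, so the vector defining $X_l$ vanishes exactly on $I_l$. By Lemma~\ref{l:sum} the map $X_l\to Y_{I_l}\times\CP^1$ is $4$-connected. Hence $X_l$ is simply connected, its second cohomology is spanned by the hyperplane class and the class of a fibre, and
$$h^{3,0}(X_l)=h^{3,0}(Y_{I_l})\ .$$
These numbers are pairwise distinct by Lemma~\ref{l:degrees}.

By Lemma~\ref{l:Moser}, for a large integer $a$ the integral K\"ahler form $\Omega+a\pi^*\theta$ on $X_1$ is symplectomorphic to a K\"ahler form on each $X_l$. Finally, the canonical bundle of $X(c)$ is the pullback, under the finite map to $\CP^3\times\CP^1$, of the line bundle of bidegree
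$$\Big(\sum_j(m_j-1)-4\ ,\ \sum_j(m_j-1)c_j-2\Big)\ .$$
It is therefore ample for each $X_l$.
\end{proof}

\section{Higher dimensions}

The remaining two theorems follow by taking products.

\begin{proof}[Proof of Theorem~\ref{main2}]
We saw in the introduction that the listed numbers are symplectic invariants. For the converse we use the Hodge ring of~\cite{KS}, graded by dimension. In degree $n$ it consists of the polynomials $\sum h^{p,q}u^pv^q$ satisfying the K\"ahler symmetries of an $n$-fold, and it is spanned by the Hodge polynomials of projective manifolds. Over $\Q$ it is the polynomial ring on
$$A=u+v\ ,\qquad B=1+uv\ ,\qquad C=(u-v)^2\ ,$$
in degrees $1$, $1$ and $2$.

The Betti numbers, the $\sigma_r$ and the $\chi_p$ are the coefficients obtained by substituting $v=u$, $v=-u$ and $v=-1$ respectively. As homomorphisms of graded rings, these substitutions have kernels $(C)$, $(A)$ and $(A+B)$. Their common kernel is therefore the principal ideal generated by the degree four element
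$$AC(A+B)=(u+v)(u-v)^2(1+u)(1+v)\ .$$

The difference of the Hodge polynomials of two fourfolds $X_1$ and $X_2$ as in Theorem~\ref{main1} is non-zero and lies in this ideal. So it is a non-zero multiple of the generator. For every projective manifold $P$ with an integral K\"ahler form, $X_1\times P$ and $X_2\times P$ are symplectomorphic. Hence a symplectically invariant linear combination vanishes on the whole ideal, and is a combination of the listed numbers.
\end{proof}

Setting $v=0$ in $A^{a+1}B^{n-4-a}C(A+B)$ gives $u^{a+3}(1+u)$, for $0\leq a\leq n-4$. This justifies the statement about the $h^{p,0}$ made after Theorem~\ref{main2}.

\begin{proof}[Proof of Theorem~\ref{main3}]
Let $P$ be a projective manifold of dimension $n-4$ with ample canonical bundle, or a point if $n=4$. The products $X_l\times P$ give $k$ complex structures with ample canonical bundles on one integral symplectic manifold. They have pairwise distinct Hodge numbers, by the K\"unneth formula.

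Let $\eta$ be a connection form on a circle bundle over this manifold whose curvature is the symplectic form. By the Boothby--Wang construction, each of the complex structures lifts to a regular negative Sasaki structure with contact form $\eta$. Its basic Hodge numbers are the Hodge numbers of the base; see~\cite[Section~2]{KP}.
\end{proof}

\end{document}
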